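\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\newcommand\an{\mathrm{an}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\KK{\mathbb{K}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\BB{\mathbf{B}}
\newcommand\Gm{\mathbb{G}_m^{\an}}
\newcommand\eps{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

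\title[Hyperbolicity in mixed characteristic]{The Green--Griffiths--Lang conjecture over non-archimedean fields of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an algebraically closed complete extension of $\QQ_p$, for instance $\CC_p$. We prove that no analytic map from $\mathbb G_m$ to a variety of general type over $K$ is Zariski dense, in any positive dimension. Hence a proper variety over $K$ all of whose subvarieties are of general type is $K$-analytically Brody hyperbolic, whatever its reduction. In mixed characteristic, the conjecture of Javanpeykar and Vezzani thus follows from a purely algebraic conjecture of Lang. The proof uses jets with values in Fontaine's ring $B_{\mathrm{dR}}^+$.
\end{abstract}

\maketitle

\section{Introduction}
Entire curves in a variety of general type are expected to be algebraically degenerate. In this paper we prove the $p$-adic form of this prediction of Green, Griffiths and Lang.

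\subsection{The non-archimedean conjecture}
Let $K$ be an algebraically closed complete non-archimedean field of characteristic zero. Following Javanpeykar and Vezzani \cite{JV}, we call a variety $X$ over $K$ \emph{$K$-analytically Brody hyperbolic} if all analytic maps from connected algebraic groups to $X$ are constant. A proper variety is \emph{groupless} if it receives no non-constant morphism from an abelian variety.

\begin{conjecture}[{\cite[Conjecture 1.1]{JV}}]\label{conj}
A groupless proper scheme over $K$ is $K$-analytically Brody hyperbolic.
\end{conjecture}

The main theorem of \cite{JV} gives the conclusion when $X$ has a proper model over $\OO_K$ with groupless special fiber. This hypothesis already fails for Mumford curves. Our results require no model.

\begin{theorem}[Degeneracy of analytic tori]\label{thm:main}
Suppose that $K$ has residue characteristic $p>0$. Let $X$ be an integral proper variety of general type over $K$ with $\dim X>0$. Then no morphism $\Gm\to X^{\an}$ has Zariski dense image.
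\end{theorem}

There is no condition on the growth of the map or on its field of definition.

\begin{theorem}[Hyperbolicity from the generic fiber]\label{thm:hyp}
Suppose that $K$ has residue characteristic $p>0$. Let $X$ be a proper scheme over $K$ all of whose integral closed subvarieties are of general type. Then $X$ is $K$-analytically Brody hyperbolic.
\end{theorem}

For such $K$, the only part of Conjecture \ref{conj} that remains is Lang's algebraic conjecture that groupless varieties are of general type. We do not prove that conjecture, and we do not treat residue characteristic zero.

\subsection{Applications}
Qin and Tian \cite{QT} have shown that every subvariety of a Brody hyperbolic complex projective variety is of general type. By the Lefschetz principle, Theorem \ref{thm:hyp} then gives the following.

\begin{corollary}[Complex hyperbolicity implies $p$-adic hyperbolicity]
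Let $K$ be as in Theorem \ref{thm:main}, and let $X$ be a projective variety over a common subfield of $\CC$ and $K$. If $X_\CC$ is Brody hyperbolic, then $X_K$ is $K$-analytically Brody hyperbolic.
\end{corollary}

The geometric Lang theorem, as stated in \cite[Theorem 3.4]{SF}, says that the subvarieties not of general type of a variety of general type lie in a proper closed subset. By Theorem \ref{thm:main}, this subset contains all non-constant analytic images of $\mathbb G_m$. Neither of these recent results is used below.

\subsection{Earlier work}
Cherry \cite{Ch} treated subvarieties of abelian varieties, and Morrow \cite{Mo} those of semi-abelian varieties. Cherry and Ru \cite{CR} used symmetric differentials. For Shimura varieties and period images over discretely valued fields, see \cite{OSZ,BOSY}. Over $\CC$, Guo, Hou and Xie \cite{GHX} recently settled the case of surfaces; they report that higher dimensions remain open.

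Arithmetic jet spaces go back to Buium \cite{Bu}. Witt jets were used by OpenAI \cite{OAI} to bound algebraic curves on varieties of general type; see \cite[\S2.1]{GHX}. Our jets are a variant of these. Section \ref{sec:aux} adapts Demailly's probabilistic count of jet differentials \cite{De}, in an algebraic form close to Cadorel's \cite{Ca}. Proposition \ref{prop:BM} uses the algebraization method of Bogomolov--McQuillan \cite{BM} and Bost \cite{Bo}.

\subsection{Outline of the proof}
To a Zariski dense map $f$ we attach a movable curve class (Section \ref{sec:heights}). Ordinary jets show that $f$ is tangent to a foliation whose conormal bundle has positive degree (Section \ref{sec:fol}). A leaf depends on finitely many parameters, and this lets us lift $f$ to $B_{\mathrm{dR}}^+$ transversally to the foliation, with small denominators (Section \ref{sec:lift}). An auxiliary function on such lifts is then very small along $f$, which contradicts a zero estimate (Section \ref{sec:proof}).

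\section{The height of an analytic torus}\label{sec:heights}

\begin{assumption}\label{ass}
The field $K$ has residue characteristic $p$, with $|p|=1/p$. The variety $X$ is smooth, projective, of general type and of positive dimension, and $f\colon\Gm\to X^{\an}$ is Zariski dense.
\end{assumption}

We will derive a contradiction. Embed $K(X)$ in the field of meromorphic functions of $z$ by means of $f$, and put $D=z\,d/dz$. Let $F_j$ be the field generated by the derivatives of order at most $j$ of elements of $K(X)$, and put $F=\bigcup F_j$. Let $\mathbf x$ be the tuple of affine coordinates on $X$ given by a very ample divisor $H$.

\subsection{Discarding deep mass}
We use potential theory on the Berkovich line \cite{BR}. Let $\eta$ be the Gauss point, and put $A(r)=\{e^{-r}\leq|z|\leq e^r\}$. The \emph{depth} $\dep(y)$ of a point is its distance to the skeleton of $\Gm$. The depth of a disc is that of its boundary. We write $\dep(y\wedge y')$ for the length of the common part of the paths from the skeleton to $y$ and $y'$. The Green function of $A(r)$ satisfies $\dep(y\wedge y')\leq G(y',y)\leq r+\dep(y)$ and $2G(\eta,y)=r-|\log|z|_y|$.

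For a meromorphic $\varphi=g_1/g_0$ with $g_0,g_1$ coprime, let $\mu_\varphi$ be the Laplacian of $\log\max(|g_0|,|g_1|)$. It is a positive integral measure, finite on each $A(r)$. Its support is the preimage of the Gauss point.

\begin{lemma}\label{lem:cap}
Consider finitely many $\varphi$ such that $\mu_\varphi$ gives mass at most $a$ to the points of $A(r)$ of depth at most $d$. We can write each $\varphi$ as $g_1/g_0$, with $g_i$ meromorphic, so that at all these points:
\begin{enumerate}
\item $e^{-a(2r+\dep)}\leq\max(|g_0|,|g_1|)\leq1$;
\item any polynomial over $\OO_K$ in all the $g_i$ is within $e^{\dep-d}$ of a function that is analytic and bounded by $1$ on $A(r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start from coprime $g_0,g_1$. For each open disc $\Delta$ of depth $d$ carrying mass, divide both by $(z-z_\Delta)^{\mu_\varphi(\Delta)}$, where $z_\Delta\in\Delta$. Then $\log\max|g_i|$ has no flux into these discs. After multiplication by a monomial, its maximum outside them is $0$ and its slopes there are at most $a$. This gives (1).

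For (2), take the Mittag-Leffler decomposition on the complement of all the discs. Each polar part is bounded by $1$ there and vanishes at infinity. It is therefore at most $e^{\dep-d}$.
\end{proof}

\begin{proposition}\label{prop:domain}
Let $\Phi\subset F^\times$ be finite and let $n\geq40$. There are numbers $r,T,S,d$, a domain $\Sigma\ni\eta$ obtained from $A(r)$ by removing finitely many open discs, and units $\varphi^\flat$ on $\Sigma$ for $\varphi\in\Phi$, with the following properties. Let $\omega$ be the harmonic measure of $\eta$ on the finite set $\partial\Sigma$, and put $t=\int\log^+|\mathbf x|\,d\omega$.
\begin{enumerate}
\item We have $n\leq T\leq S$, $r\leq2T$, $T^{10}S\leq d$ and $n\log d\leq t\leq S$.
\item Both $|\int\log|\varphi|\,d\omega|$ and $\int\log^+\bigl(|D\varphi|/\max(1,|\varphi|)^2\bigr)d\omega$ are at most $t/n$.
\item We have $|\log|\varphi^\flat||\leq S$ on $\Sigma$, and $|\varphi^\flat-\varphi|\leq e^{-T^2S}$ on $\partial\Sigma\cup\{\eta\}$. For each point $\zeta$ of $\Sigma$ with values in a complete field, there is a point $\zeta'$ of $A(r)$ of depth at most $d$, with values in an extension, such that $|\varphi^\flat(\zeta)-\varphi(\zeta')|\leq e^{-T^2S}$ for all $\varphi\in\Phi$.
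\item The measure $\mu_\varphi$ gives mass at most $d^2$ to the points of $A(r+1/d)$ of depth at most $d^n$. It has no mass of depth greater than $d$ on $|z|=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write the elements of $\Phi$ as quotients of polynomials in $\mathbf x,\dots,D^j\mathbf x$. Add to $\Phi$ the denominators and the non-zero entries of these tuples. Put $\mu=\sum\mu_\varphi$ and
\[
T(r,\ell)=\int_{\dep\leq\ell}\bigl(r-|\log|z||\bigr)^+d\mu .
\]
Start with $\ell\geq1$ exceeding the depth of some point of mass, and with $r$ very large in terms of $\Phi,n,\ell$. Given $(r,\ell)$, put $T=T(r,\ell)$ and $d=\ell T^n$.

If $T(r+1/T,d)>T+\sqrt T$, replace $(r,\ell)$ by $(r+1/T,d)$. Otherwise, if $T(r+1/T,d^n)>d$, replace it by $(r+1/T,d^n)$. Both steps preserve $\log\ell\leq T^{2/3}$ and increase $T$ by at least $\sqrt T$. So $r$ stays bounded, and the process stops. We then have $r\leq2T$, $\log d\leq2T^{2/3}$, and (4). Moreover, the mass of depth at most $d$ in $A(r+1/2T)$ is at most $4T^2$.

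Apply Lemma \ref{lem:cap} on the latter annulus. Let $g_i^\flat$ be the analytic approximation to $g_i$, and put $\varphi^\flat=g_1^\flat/g_0^\flat$. By Jensen's formula, all the $g_i^\flat$ together have at most $T^5$ zeros in $A(r)$. Remove the open discs of depth $\ell'=\ell T^{10}$ around these zeros to obtain $\Sigma$, and put $S=\ell T^{20}$. On $\Sigma$ we have $|\log|g_i^\flat||\leq\ell T^{16}$. Now (3) follows, with $\zeta'$ a generic point of the disc of depth $\ell T^{30}$ around $\zeta$.

Since $\varphi^\flat$ is a unit, $\int\log|\varphi|\,d\omega=\log|\varphi|_\eta$. By superharmonicity,
\begin{equation}\label{eq:super}
\int\dep(\zeta\wedge y)\,d\omega(\zeta)\leq G(\eta,y).
\end{equation}
In particular, the boundaries of the removed discs have total measure at most $T^5r/\ell'\leq2/(\ell T^4)$.

The second integrand in (2) vanishes on the skeleton. Let $\zeta\in\partial\Sigma$ have depth $\ell'$. Let $h$ be the maximum of $\ell$ and the numbers $\dep(\zeta\wedge y)$, where $y$ runs over the points of mass with depth in $(\ell,2\ell']$. We claim that the integrand at $\zeta$ is at most $h$.

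For $h=\ell'$ this is Cauchy's estimate. Otherwise, take the open disc of depth $h$ containing $\zeta$, and remove the open discs of depth $2\ell'$ that carry mass. On what remains, $\varphi$ omits the Gauss point, so $\varphi$ or $1/\varphi$ is bounded by $1$. At $\zeta$, its regular part has derivative at most $e^h$, and its polar parts have derivative at most $1$. This proves the claim. By \eqref{eq:super}, the integral is at most $1+\sqrt T$.

Finally, apply the Poisson--Jensen formula on $\Sigma$ to $\max|g_i^\flat|$. In depth at most $\ell$ its Riesz measure is $\mu_\varphi$, and the Green function of $\Sigma$ is within $2(r+\ell)/(\ell T^4)$ of $G(\eta,\cdot)$. Hence $\sum_\varphi\int\log^+|\varphi|\,d\omega\geq T/3$. By the two estimates just proved, this sum is $O_\Phi(t+\sqrt T)$. Thus $T=O_\Phi(t)$, which gives (1) and (2).
\end{proof}

\subsection{Degrees and slopes}
Fix such data for each \emph{index} $(\Phi,n)$, and fix a cofinal ultrafilter on the directed set of indices. Limits and the words ``almost all'' refer to it. Constants $C$ are independent of the index. For a function $h$ on the absolute values of $F$ extending that of $K$, put
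\[
\langle h\rangle=\lim\frac1t\int h\,d\omega .
\]
We call $h$ \emph{null} if $\langle|h|\rangle=0$.

A \emph{model} is a smooth projective variety whose function field is a subfield of $F$. A divisor $\Delta$ on a model has a local Weil function $\lambda_\Delta$, taken non-negative if $\Delta$ is effective. Put $\deg\Delta=\langle\lambda_\Delta\rangle$. By Proposition \ref{prop:domain}(2), this is finite and vanishes on principal divisors. It is non-negative on effective divisors, so it is a movable curve class on each model. As $\deg H=1$, we have $\deg K_X>0$. Also,
\begin{equation}\label{eq:ldl}
\log^+|D\varphi|\leq2\log^+|\varphi|+\text{null}\qquad(\varphi\in F).
\end{equation}

\begin{lemma}\label{lem:generic}
Let $\Delta_1$ be an effective divisor on a model. Every irreducible algebraic family of effective divisors without base points has a member $\Delta_0$ with $\min(\lambda_{\Delta_0},\lambda_{\Delta_1})$ null.
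\end{lemma}
\begin{proof}
Let $e$ be the dimension. Since $K$ is uncountable, we can choose uncountably many members, any $e+1$ of which have empty intersection. Any finite sum of the corresponding minima is at most $e\lambda_{\Delta_1}+O(1)$. So only countably many of them are not null.
\end{proof}

A \emph{bundle} is a finite-dimensional $F$-vector space that comes from a given vector bundle on a model, up to pull-back. Subspaces and quotients of bundles are bundles. Let $\mu_{\max}$ be the supremum of the slopes $\deg/\rk$ of subspaces, and $\mu_{\min}$ the infimum of those of quotients. Both are finite. The tensor product theorem for movable classes \cite{GKP}, applied on each model, gives $\mu_{\max}(E\otimes E')\leq\mu_{\max}(E)+\mu_{\max}(E')$.

A linear map of bundles is \emph{bounded} if $\log^+$ of its norm is null. Bounded isomorphisms do not decrease the degree. Hence a bounded map $E\to E'$ vanishes if $\mu_{\min}(E)>\mu_{\max}(E')$.

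\section{Auxiliary functions from two charts}\label{sec:aux}
The result of this section will be applied to ordinary jets and to arithmetic jets. We use only two charts, so that there is no cocycle condition and transition functions may be replaced by approximations.

Let $Y$ be a smooth projective variety with a vector bundle $V$ of rank $e\geq1$ and effective divisors $\Delta_0,\Delta_1$. Assume that $Y\setminus\Delta_1$ is affine and that $V$ is trivialized on it. This fixes $\lambda_{\det V}$. Let $v_1,\dots,v_k$ be vectors of $V^\vee$ whose coordinates are independent variables over $K(Y)$, and let $\KK$ be an algebraic closure of $K(Y)(v)$.

We consider absolute values on $\KK$ that are trivial on $K$ (\emph{first kind}) or extend that of $K$ (\emph{second kind}). Each gives a norm on $V^\vee$ and a number $\delta=\exp(\lambda_{\Delta_0}+\lambda_{\Delta_1})$. Fix a polydisc in $Y^{\an}$. Together with the unit polydisc in the variables $v$, it defines a \emph{Gauss norm} on $K(Y)(v)$.

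\begin{definition}
A \emph{change of charts of order $a$ and constant $c$} is a system $u_j=v_j+G_j$, $1\leq j\leq k$, with $G_j$ algebraic over $K(Y)(v_1,\dots,v_{j-1})$, such that
\begin{equation}\label{eq:order}
\Lambda\geq\delta^{2a}\ \text{ and }\ \|v_i\|\leq\Lambda^i\delta^{-a}\ (i<j)\quad\Longrightarrow\quad\|G_j\|\leq c\,\Lambda^j\delta^{-a}.
\end{equation}
This is required for all real $\Lambda$ and both kinds of absolute value, with $c$ replaced by $1$ for the first kind.
\end{definition}

Put $H_k=1+\frac12+\dots+\frac1k$, $N_0=\log^+\max\|u_j\|$ and $N_1=\log^+\max\|v_j\|$.

\begin{proposition}\label{prop:aux}
Given $a$, there is $R>0$ such that for every large $k$ and every $c$ there is $C$ with the following property. For each change of charts of order $a$ and constant $c$, there are $m\geq1$ and $P\in K(Y)(v,G)$ such that
\begin{equation}\label{eq:P}
\tfrac1m\log|P|\leq R\lambda_{\Delta_1}-H_k\lambda_{\det V}+C\lambda_{\Delta_\alpha}+CN_\alpha+C\qquad(\alpha=0,1).
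\end{equation}
The last term may be omitted for the first kind of absolute value. The maximum of $|P|$ over the extensions of the Gauss norm is $1$.
\end{proposition}
\begin{proof}
We may take $a$ to be an integer. Pass to a smooth modification $Y'$ on which $V$ has a full flag and $\Delta_\alpha=E+\Delta'_\alpha$, with $E,\Delta'_0,\Delta'_1$ effective and $\Delta'_0\cap\Delta'_1=\emptyset$. Put $U_\alpha=Y'\setminus\Delta'_\alpha$ and $V'=V(2aE)$.

\emph{A graded algebra.} Let $w$ be a variable of weight one, and put $\mathcal A_0=\bigoplus_i\OO(4aiE)w^i$. Let $\mathcal A'_{j-1}$ be the normalization of $\mathcal A_{j-1}$ in the finite extension generated by $G_j$. Define $\mathcal A_j$ by adjoining to it $w^j\theta(u_j)$ on $U_0$ and $w^j\theta(v_j)$ on $U_1$, for local sections $\theta$ of $V'$. By \eqref{eq:order} with $\Lambda=1/|w|$, the element $w^j\theta(G_j)$ is integral on $U_0\cap U_1$. So the two definitions agree, and $\mathcal A_j$ has a filtration with associated graded $\mathcal A'_{j-1}\otimes\Sym V'$.

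\emph{Counting sections.} Let $A$ be ample on $Y'$, put $n=\dim Y$, and let $L=R'A-H_k\det V'$. We seek a section of $\mathcal A_k\otimes\OO(mL)$ of weight $m(ke+1)$, with $m$ large and divisible.

The function $\chi_1=h^0-h^1$ is superadditive in short exact sequences. The module $\mathcal A'_{j-1}$ contains a direct sum of shifted and twisted copies of $\mathcal A_{j-1}$ with torsion cokernel. After tensoring with the symmetric algebras of the later steps, this cokernel contributes $O(m^{n+ke-1})$. It therefore suffices to show that
\begin{equation}\label{eq:sum}
\sum\chi_1\Bigl(4an_0E+\sum_{j,i}n_{ji}V'_i+mL\Bigr)\gg m^{n+ke},
\end{equation}
also after a fixed shift and twist. Here the $V'_i$ are the graded pieces of the flag, and the sum is over $n_0+\sum jn_{ji}=m(ke+1)$.

Write the divisor in \eqref{eq:sum} as $m(R'A+\Xi)$. As $m\to\infty$, the numbers $n_0/m$ and $jn_{ji}/m$ are distributed as $ke+1$ independent standard exponential variables divided by their mean. This mean is $1+O(k^{-1/2})$, and $\sum j^{-2}<\infty$. Hence the $(n+1)$-st moment of $\|\Xi\|$ is bounded independently of $k$, for $k$ large.

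Fix a small $\epsilon>0$. If $\|\Xi\|\leq\epsilon R'$, then $\chi_1\gg(mR')^n$ by Fujita vanishing and Riemann--Roch. In every case $h^1\ll m^n(R'+\|\Xi\|)^n$. So \eqref{eq:sum} holds for some $R'$ independent of $k$. Write the resulting section as $Pw^{m(ke+1)}$.

\emph{The estimates.} Since $\Delta_1$ is big, we may assume $R'A\leq R\Delta_1$. For an absolute value of the first kind with center in $U_\alpha$, \eqref{eq:P} follows from the integrality of the section. If the center is on $\Delta'_\alpha$, it is in $U_{1-\alpha}$ and $\log\delta\leq2\lambda_{\Delta_\alpha}$. Then \eqref{eq:order} gives $N_{1-\alpha}\leq C(N_\alpha+\lambda_{\Delta_\alpha})$, and \eqref{eq:P} follows again.

Consequently, the $i$-th coefficient of the characteristic polynomial of $P$ over $K(Y)(v)$, or over $K(Y)(u)$, is a section of the $im$-th power of a fixed line bundle on $\PP(\OO\oplus V^{\oplus k})$. By the Bernstein--Walsh inequality, its supremum norm is at most $C^{im}$ times its Gauss norm. Normalize $P$ as stated. We obtain \eqref{eq:P} for $\alpha=1$ and the second kind. At the Gauss point for the variables $u$, the $v_j$ are bounded by \eqref{eq:order}, so $|P|\leq C^m$ there. The case $\alpha=0$ now follows in the same way.
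\end{proof}

\section{A foliation with positive conormal bundle}\label{sec:fol}
The derivation $D$ acts on $\Omega=\Omega_{F/K}$. Let $\Omega_j$ be the span of $dF_j$, and put $\gr_j=\Omega_j/\Omega_{j-1}$. The maps $D\colon\gr_j\to\gr_{j+1}$ are linear and surjective, hence bijective for $j\geq j_0$, say, with $j_0\geq1$. For a model $Z$, the span $\Omega_Z\subset\Omega$ of $dK(Z)$ is a bundle. Degrees ``on $Z$'' refer to the induced structure on its subquotients.

Let $E$ be a subspace of $\Omega_Z$, or of its image in a quotient of $\Omega$ by a $D$-stable subspace. By \eqref{eq:ldl}, the linear surjection $E\to(E+DE)/E$ is bounded when the target is taken on a high enough model. On that model,
\begin{equation}\label{eq:DE}
\mu_{\min}(E+DE)\geq\mu_{\min}(E).
\end{equation}

\subsection{An upper bound}

\begin{proposition}\label{prop:upper}
Let $i\geq j_0$, and let $Z'$ be a model with $K(Z')\supset F_i$. Then $\deg\gr_i\leq0$ on $Z'$.
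\end{proposition}
\begin{proof}
We may assume $\gr_i\neq0$. First let $Z$ be a model of a finite extension of $F_i$. Let $Y\to Z$ be a modification on which $V=\gr_i$ is a locally free quotient of the pull-back of $\Omega_Z$.

Choose a tuple $x^1$ in $K(Z)$ such that $dx^1$ is a basis of $V$. On $K(Z)$ we have $D=\partial_0+\sum_l(Dx^1_l)\partial_l$ for certain rational vector fields $\partial_l$ on $Z$. Choose $\Delta_1$, with affine complement, outside which these fields are regular and $dx^1$ is a frame.

Take for $x^0$ the ratios of linear forms on $Z$. Let $\Delta_0$ be the sum of the divisors of their common denominator and of their Jacobian in $\det V$. By Lemma \ref{lem:generic}, we may assume that $\min(\lambda_{\Delta_0},\lambda_{\Delta_1})$ is null.

View $u_j=D^jx^0$ and $v_j=D^jx^1$ as vectors of $V^\vee$ through the frames $dx^0$ and $dx^1$. The coordinates of the $v_j$ are algebraically independent over $K(Z)$. The difference $u_j-v_j$ is a sum of terms with $n$ factors $v_l$ of total weight $j-n'$, where $n+2n'\geq2$. The coefficient of such a term is at most $\delta^{C(n+n')}$, with $C$ independent of $j$. So \eqref{eq:order} holds with $a=2C$.

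Proposition \ref{prop:aux} gives $P\in F^\times$. At each absolute value, choose $\alpha$ to minimize $\lambda_{\Delta_\alpha}$. Then $\lambda_{\Delta_\alpha}$ and $N_\alpha$ are null, by \eqref{eq:ldl}. Thus $0\leq R\deg\Delta_1-H_k\deg V$ for all large $k$, and $\deg V\leq0$.

Now let $Z'$ be arbitrary, with $K(Z')\subset F_{i+c}$. On finitely many charts of a modification, $\gr_i$ is generated by forms $\theta=\sum a_l\,dx_l\in\Omega_i$ with $a_l,x_l$ regular. Fix $j>2c$ and put
\[
y_\theta=\sum_l\sum_{s\leq c}\binom js D^sa_l\cdot D^{j-s}x_l .
\]
Then $dy_\theta\equiv D^j\theta\pmod{\Omega_{i+j-1}}$, so $y_\theta$ is algebraic over $F_{i+j}$. Let $Z$ be a model of the field generated over $F_{i+j}$ by the $y_\theta$, on which they are morphisms to $\PP^1$. By \eqref{eq:ldl}, $\log^+|y_\theta|$ is null where the $a_l,x_l$ are bounded. Hence $D^j$ is a bounded isomorphism from $\gr_i$ on $Z'$ to $\gr_{i+j}$ on $Z$, and the first case applies.
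\end{proof}

\subsection{A lower bound}
For a subspace $N\subset\Omega$ and $\mu>0$, let $N^\mu$ be the union of the finite-dimensional subspaces of $N$ that have $\mu_{\min}>-\mu$ on some model. It is a subspace. On every model $Z$,
\begin{equation}\label{eq:HN}
\mu_{\max}\bigl((N\cap\Omega_Z)/(N^\mu\cap\Omega_Z)\bigr)\leq-\mu .
\end{equation}
Indeed, on some higher model $Z'$ there is a subspace $E\subset N\cap\Omega_{Z'}$ that contains $N^\mu\cap\Omega_Z$ and has $\mu_{\min}(E)>-\mu$. Take $E$ maximal. Then $(N\cap\Omega_{Z'})/E$ has $\mu_{\max}\leq-\mu$, and our quotient injects into it.

\begin{proposition}\label{prop:BM}
We have $\Omega^\mu=\Omega$ for every $\mu>0$.
\end{proposition}
\begin{proof}
By \eqref{eq:DE}, $\Omega^\mu$ is stable under $D$. So it suffices to show that the image $Q$ of $\Omega_X$ in $\Omega/\Omega^\mu$ is zero. Suppose that its rank $e$ is positive.

If $\mu_{\min}(E)>-\mu$, then the linear map $E\to\bigwedge^2(\Omega/\Omega^\mu)$ induced by $d$ is bounded on a high model, and so vanishes by \eqref{eq:HN}. Thus the annihilator $\mathfrak g\subset\mathrm{Der}_K(F)$ of $\Omega^\mu$ is a Lie algebra. Let $G\subset F$ be its field of constants.

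Put $\Gamma=H^0(X,mH)\subset F$. Let $\Gamma_j\subset\Gamma\otimes F$ consist of the $\sum s_i\otimes c_i$ with $\sum c_i\,\partial_1\cdots\partial_ls_i=0$ for all $l<j$ and all $\partial_1,\dots,\partial_l\in\mathfrak g$. On $\Gamma_j$, the same expression with $l=j$ is symmetric and multilinear, and it vanishes if $\partial_j$ kills $K(X)$. It embeds $\Gamma_j/\Gamma_{j+1}$ in $\Sym^jQ\otimes\OO(mH)$.

This embedding is bounded when $Q$ is taken on a high model. To see this, choose models $Z_0=X,Z_1,\dots,Z_j$ such that the image of $\mathfrak g$ in the tangent bundle of $Z_l$ is a subbundle on $Z_{l+1}$. Its local frames take regular functions on $Z_l$ to regular functions on $Z_{l+1}$, and we compute with these frames.

The quotient of $\Gamma\otimes F$ by $\Gamma_\infty=\bigcap\Gamma_j$ has non-negative degree. By \eqref{eq:HN},
\[
\sum_j(m-j\mu)\rk(\Gamma_j/\Gamma_{j+1})\geq0 .
\]
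So at least half of its rank comes from $j\leq2m/\mu$, and this rank is $O(m^e)$. The space $\Gamma_\infty$ is stable under the action of $\mathfrak g$ on the $c_i$, so it is defined over $G$. Hence $K(X)G$ has transcendence degree at most $e$ over $G$.

We obtain a fibration of models $\pi\colon Z\to B$ with $K(B)\subset G$, $K(Z)=K(X)K(B)$ and $\Omega_Z/\Omega_B=Q$. By \cite[Theorem 2.1]{AK}, we may make $\pi$ toroidal by modifying $Z$ and $B$. The cotangent bundle $Q'$ of the foliation by fibers is then generated by $\Omega_Z$ and the forms $dx/x$, where $x$ is a local equation of a vertical boundary component. Such an $x$ divides a local equation $y$ of the boundary of $B$.

Modulo $\Omega_B$, the form $dx/x$ is a constant multiple of $d\log(x^i/y^l)$ for all $i\geq1$. Fix an integer $N$. By Dirichlet's theorem, at each absolute value one of these functions with $i,l\leq N^2$ satisfies $|\log|x^i/y^l||\leq|\log|y||/N$. Apply \eqref{eq:HN} on a model where they are all morphisms to $\PP^1$, and let $N\to\infty$. This gives $\deg Q'\leq-e\mu<0$.

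By Campana--P\u{a}un \cite{CP}, a foliation whose canonical class is not pseudo-effective is tangent to a covering family of rational curves. The general fibers of $\pi$ map birationally onto their images in $X$. So $X$ is uniruled, a contradiction.
\end{proof}

\subsection{The foliation}

\begin{theorem}\label{thm:fol}
There are a finitely generated field $F'\subset F$, an integrable subspace $W\subset\Omega_{F'/K}$ annihilated by $D$, and $c_0>0$, such that $\deg W\geq c_0$ and $\deg(\Omega_Z/W)\leq0$ on all sufficiently high models $Z$ of $F'$.
\end{theorem}
\begin{proof}
Let $\Theta\subset\Omega_{j_0}$ be the largest finite-dimensional $D$-stable subspace of $\Omega$, and put $M=\Omega/\Theta$. We claim that the image in $M$ of any $\Omega_Z$ has $\mu_{\max}\leq0$.

If not, it contains $E_0\neq0$ with $\mu_{\min}(E_0)=c>0$. Let $\mu>0$. Proposition \ref{prop:BM} gives $E\supset\Omega_Z+\Omega_X$ with $\mu_{\min}(E)>-\mu$ on a model of some $F_i$. Inside $\Omega_{i+j}/\Omega_{j_0}$, consider the images of $\sum_{l\leq j}D^lE_0$ and $\sum_{l\leq j}D^lE$. The first has rank at least $j-O(1)$. The second has rank $j\rk\gr_{j_0}+O(1)$ and bounded codimension. Apply \eqref{eq:DE} to $E_0$, $E$ and $\Omega_i$. On a high model we get
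\[
\deg(\Omega_{i+j}/\Omega_{j_0})\geq(c-\mu\rk\gr_{j_0})\,j-O(1).
\]
For $\mu$ small and $j$ large, this contradicts Proposition \ref{prop:upper}.

The linear map $\Theta\to\bigwedge^2M$ induced by $d$ commutes with $D$. The contractions of the elements of its image span a finite-dimensional $D$-stable subspace of $M$, which must be zero. So $\Theta$ is integrable. Since $\Theta$ is $D$-stable, $N=\{\theta\in\Theta:\theta(D)=0\}$ is integrable too. The functional $\theta\mapsto\theta(D)$ is bounded by \eqref{eq:ldl}. Hence the image of each $\Omega_Z$ in $\Omega/N$ has $\mu_{\max}\leq0$.

Put $W=N^\mu$. The map $W\to\bigwedge^2(\Omega/W)$ lands in $(N/W)\wedge(\Omega/W)$, whose slopes are at most $-\mu$. So it vanishes, and $W$ is integrable. The image of each $\Omega_Z$ in $\Omega/W$ has $\mu_{\max}\leq0$. Therefore $\deg(W\cap\Omega_X)\geq\deg K_X$, and $\deg W\geq\deg K_X-\mu\dim\Theta$ on high models. Take $\mu$ small and $F'$ large.
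\end{proof}

\section{Lifting a leaf to $B_{\mathrm{dR}}^+$}\label{sec:lift}

\subsection{Lifting finitely many numbers}
Let $\mathsf C$ be a complete algebraically closed extension of $K$. Let $\vartheta\colon B_{\mathrm{dR}}^+(\mathsf C)\to\mathsf C$ be Fontaine's map, with kernel generated by $\xi=p-[p]$. Here $[u]$ denotes the Teichm\"uller lift of a chosen compatible system of $p$-power roots of $u$.

Every element can be written as $\sum\xi^i[u_i]$. For $\rho<|p|$, put $\|\sum\xi^i[u_i]\|_\rho=\sup|u_i|\rho^i$. If $|u'|\leq|u|$, then $[u]+[u']-[u+u']\in\xi[u]A_{\inf}$. It follows that this norm is independent of choices and multiplicative. The elements with $|u_i|\rho^i\to0$ form a Banach $\QQ_p$-algebra $\BB_\rho(\mathsf C)$. An element whose constant term strictly dominates is a unit, and each unit $x$ has norm $|\vartheta(x)|$.

The next lemma is an analogue for $\BB_\rho$ of the Dwork--Robba bound \cite{DR} for \'etale covers of a disc.

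\begin{lemma}\label{lem:split}
A monic polynomial of degree $n$ over $\BB_\rho$ with invertible discriminant splits over $\BB_{\rho/(5n^2)}$.
\end{lemma}
\begin{proof}
Pass to a subfield of $\mathsf C$ with countable value group and decrease $\rho$ slightly, so that $\rho\notin|\mathsf C^\times|$. Then the completion $E$ of $\BB_\rho[1/\xi]$ is a field. Let $A$ be the \'etale $\BB_\rho$-algebra defined by the polynomial. On $A\otimes E$, choose a norm $N$ that has an orthogonal basis and lies between the spectral norm $\|\cdot\|$ and $2\|\cdot\|$.

The group $\mathrm{SL}_n(\BB_\rho[1/\xi])$ is dense in $\mathrm{SL}_n(E)$. So there is an orthogonal basis $w_1,\dots,w_n$ in $A$ whose determinant is a unit times $\xi^r$. If $r>0$, there is a non-trivial relation $\sum[c_l]w_l\in\xi A$. Choose $i$ with $|c_i|N(w_i)$ maximal, and replace $w_i$ by $\xi^{-1}\sum[c_l]w_l$. This preserves orthogonality and lowers $r$. Thus $A$ has an orthogonal basis $(w_i)$.

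For $0\neq v\in A\otimes E$, let $v'$ be the inverse of $v$ on a field factor where $\|v\|$ is attained, and $0$ on the others. Then $|\mathrm{Tr}(vv')|\geq\|v\|\|v'\|/n$. Hence the trace-dual basis satisfies $\|w_i^*\|\|w_i\|\leq2n$.

Let $\chi\colon A\to\mathsf C$ lie over $\vartheta$. The element $e=\sum[\chi(w_i)]w_i^*$ has norm at most $2n$, and modulo $\xi$ it is the idempotent of $\chi$. Since $\xi$ divides $e^2-e$, the latter is topologically nilpotent over $\BB_{\rho/(5n^2)}$. So all these idempotents lift.
\end{proof}

\begin{lemma}\label{lem:good}
For each $N$ there is an integer $\kappa$ with the following property. Let $h_1,\dots,h_n$ be polynomials over $\QQ$ of degree at most $n$ in $N$ variables, and put $\rho=(pn)^{-\kappa}$. Every $c\in K^{N'}$, $N'\leq N$, has a lift $\tilde c$ to $\BB_\rho(K)$ such that, for every $\mathsf C$, every $c'\in\mathsf C^{N-N'}$ has a lift $\tilde c'$ to $\BB_\rho(\mathsf C)$ for which each $h_i(\tilde c,\tilde c')$ is zero or a unit.
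\end{lemma}
\begin{proof}
We lift one coordinate at a time, as in cylindrical algebraic decomposition. View the $h_i$ as polynomials in the last variable. Make a list of their coefficients and of the principal subresultants of $(g,g')$, where $g$ runs over the products of two truncations of the $h_i$. The length and degrees of this list are polynomial in $n$. By induction, the earlier coordinates have lifts at which its members are zero or units.

Each non-zero specialized product $h_ih_l$ then has invertible leading coefficient, and its squarefree part has invertible discriminant. Divide $\rho$ by a fixed power of $pn$. By Lemma \ref{lem:split}, the $h_i$ now split, and distinct roots differ by units.

Let $x\in\mathsf C$ be the last coordinate. Let $a$ be a root with $|x-\vartheta(a)|$ minimal, or $a=0$ if there are no roots. Put $\tilde x=a+[x-\vartheta(a)]$. For each root $a'$ we have $\|\tilde x-a'\|_\rho\leq|x-\vartheta(a')|$. So $\tilde x-a'$ is zero or a unit in $\BB_{\rho/2}$.
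\end{proof}

\subsection{Transversal lifts}
Let $U$ be a smooth affine variety with function field $F'$ on which $W$ defines a regular foliation, of rank $s\geq1$. Suppose that $U$ has \'etale coordinates $(x,y)$ such that $x=(x_1,\dots,x_s)$ is \'etale on the leaves. Let $\partial=(\partial_1,\dots,\partial_s)$ be the commuting vector fields along the leaves dual to $x$. Fix $k\geq1$ and a finite generating set $\Psi\subset\OO(U)\setminus\{0\}$. Spread all this out over a subring $\QQ[c]\subset K$, where $c$ is a finite tuple.

For $\rho=|p|^j$, put $\eps=\xi/p^j$. Give $B=B_{\mathrm{dR}}^+/\xi^{k+1}$ the norm $\|\sum_{i\leq k}\eps^i[u_i]\|=\max|u_i|$. We call the $u_i$ \emph{digits}. Each depends on the roots chosen for the preceding ones.

Given a homomorphism $\QQ[c]\to B(K)$ lifting the inclusion, a \emph{jet} is a $B$-valued point of $U$ over it. A jet is determined by its underlying point and its coordinates $(\tilde x,\tilde y)$. To \emph{slide} a jet $q$ by $\sigma\in(\eps B)^s$ is to replace it by $\varphi\mapsto\sum_\gamma(\partial^\gamma\varphi)(q)\,\sigma^\gamma/\gamma!$. Two jets are \emph{equivalent} if one is a slide of the other. This notion is independent of the coordinates. A jet $q$ is \emph{tame} if $\|\varphi(q)\|=|\vartheta(\varphi(q))|$ for all $\varphi\in\Psi$.

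For almost all indices, Proposition \ref{prop:domain}(3) and Hensel's lemma give a morphism $g\colon\Sigma\to U^{\an}$ with $|\varphi\circ g-\varphi^\flat|\leq e^{-T^2S/2}$ for $\varphi\in\Psi$. Let $K'$ be a complete algebraically closed extension of $K$. Let $\mathcal R$ be an absolute integral closure of $\OO(\Sigma_{K'})$. Its completion $\widehat{\mathcal R}$ is perfectoid.

\begin{theorem}\label{thm:lift}
For almost all indices, there are $\rho$ with $\log(1/\rho)=O(\log d)=o(t)$, a lift $\tilde c$ of $c$ of bounded norm, and a jet $\tilde g\in U(B(\widehat{\mathcal R}))$ over $g$ with $\tilde x=[x]$, such that at each point of the spectrum of $\widehat{\mathcal R}$ the jet $\tilde g$ is within $e^{-TS/2}$ of a slide of a tame jet.
\end{theorem}
\begin{proof}
\emph{An algebraic approximation to the leaf.} Fix $z_0\in K$ with $|z_0|=1$ and $f(z_0)\in U$, and add the coordinates of $f(z_0)$ to $c$. The construction below is made for each entry of $y$, which we again call $y$. Take an integer $m$ of size $Cd^{9s}$, and put $J=md^9$.

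By counting coefficients, there is a polynomial $\Pi(x,y)\neq0$ of degree at most $m$ that vanishes to order at least $J$ at $f(z_0)$ along the leaf. By Cramer's rule, we may take its coefficients to be polynomials in $c$ of degree $d^{O(1)}$. Let $|\Pi|$ be their largest absolute value. As $f$ is tangent to the foliation, $(\partial^\gamma\Pi)\circ f$ vanishes to order at least $J-|\gamma|$ at $z_0$.

Let $|\gamma|\leq md^2$. Apply Lemma \ref{lem:cap} to $\Psi$ on $A(r+1/d)$, with depth $d^n$ and mass $d^2$. Homogenize $\partial^\gamma\Pi$ in the $g_i$, and scale it to have integral coefficients. At the point of depth one above $z_0$ it is at most $e^{-J/2}$. For large $n$, the same holds for its analytic approximation. By Harnack's inequality, the approximation is at most $e^{-J/d^2}$ on $A(r)$. By Lemma \ref{lem:cap}(1), dehomogenizing costs a factor of at most $\exp(Cd^3(m+|\gamma|))$. Therefore
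\begin{equation}\label{eq:schwarz}
|(\partial^\gamma\Pi/\gamma!)(f(\zeta'))|\leq|\Pi|\,e^{-md^2}
\end{equation}
at the points $\zeta'$ of Proposition \ref{prop:domain}(3).

For a point or jet $q$, write the leaf through $q$ as $\mathsf x\mapsto(x(q)+\mathsf x,Y_q(\mathsf x))$. Put
\[
\Pi_q(\mathsf x,\mathsf y)=\Pi\bigl(x(q)+\mathsf x,\,Y_q(\mathsf x)+\mathsf y\bigr).
\]
We use the supremum norm on $|\mathsf x|\leq e^{-C_0S}$, $|\mathsf y|\leq\varrho:=e^{-TS}$, where $C_0$ is a large constant. Suppose that the coordinates of $q$ have norm at most $e^S$. Then the terms of order $\gamma$ in $\mathsf x$ have norm at most $|\Pi|e^{CmS-|\gamma|}$, while $\|\Pi_q\|\geq|\Pi|e^{-2mTS}$.

For $q=f(\zeta')$, \eqref{eq:schwarz} now gives $\|\Pi_q(\mathsf x,0)\|<\|\Pi_q\|$. So some dominant monomial of $\Pi_q$ involves $\mathsf y$. The same holds for $q=g(\zeta)$, since the two series differ by a translation smaller than both radii. Hence, at every point $q$ of $g(\Sigma)$,
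\begin{equation}\label{eq:dy}
\|\partial\Pi_q/\partial\mathsf y\|\geq\|\Pi_q\|/(m\varrho).
\end{equation}

\emph{Local existence.} Apply Lemma \ref{lem:good} to the following polynomials in $c$ and the coordinates of a point of $U$: the variables, equations for $\QQ[c]$ and $U$, the coefficients of $\Pi$, and the coefficients of $\Pi_q$ with $|\gamma|\leq md^2$. We obtain $\rho=d^{-O(1)}$, a lift $\tilde c$, and a tame jet $\tilde q$ over each point $q$ of $g(\Sigma)$ with $\|\Pi_{\tilde q}\|=\|\Pi_q\|$.

Put $\rho_1=\rho e^{-C_1S}$, with $C_1$ large. Call a jet $\tilde q$ over $q$ \emph{admissible} if $\tilde x=[x]$, its coordinates have $\rho_1$-norm at most $2e^S$, and $\|\Pi_{\tilde q}\|_{\rho_1}\leq2\|\Pi_q\|$. Sliding the tame jet to $\tilde x=[x]$ translates $\mathsf x$ by an element of $\rho_1$-norm less than $e^{-C_0S}$. So the result is admissible, with strict inequalities. Only finitely many coefficients matter in these inequalities. Thus a close approximation to this jet extends to an admissible jet on a rational neighborhood in the spectrum of $\widehat{\mathcal R}$.

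\emph{Uniqueness.} Let $\tilde q,\tilde q'$ be admissible over $q$, and put $\upsilon=Y_{\tilde q'}-Y_{\tilde q}$. Then $\Pi_{\tilde q'}(\mathsf x,\mathsf y)=\Pi_{\tilde q}(\mathsf x,\mathsf y+\upsilon)$, and $\xi$ divides $\upsilon$.

Suppose that $\|\upsilon\|_{\rho_2}=\varrho/(3m)$ for some $\rho_2\leq\rho_1/(10m^2)$. By \eqref{eq:dy}, the linear Taylor term of $\Pi_{\tilde q'}-\Pi_{\tilde q}$ has $\rho_2$-norm at least $\|\Pi_q\|/(3m^2)$. The higher terms have norm at most $\|\Pi_q\|/(9m^2)$. But the difference is divisible by $\xi$, so its norm is at most $2\|\Pi_q\|\rho_2/\rho_1\leq\|\Pi_q\|/(5m^2)$. This is a contradiction.

It follows that $\|\upsilon\|_\rho\leq\varrho(10m^2\rho/\rho_1)^k\leq e^{-2TS/3}$. So the local lifts of $y$ agree to this precision on overlaps. The unit ball of the sheaf $B$ is a finite successive extension of copies of $\OO^+$. Its $H^1$ on an affinoid perfectoid space is therefore almost zero, by \cite[Theorem 6.3]{Sch}. Hence the local lifts glue after corrections of norm at most $2e^{-2TS/3}$.
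\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The two charts}
Take $W$ and $c_0$ from Theorem \ref{thm:fol}, and put $\epsilon_0=c_0/(4s+4)$. Choose a high model $Z$ of $F'$ on which $\deg(\Omega_Z/W)$ is within $\epsilon_0$ of its supremum over all models of $F'$. Let $Z_1\to Z$ be a smooth modification on which $W$ is a subbundle of the pull-back of $\Omega_Z$.

Choose a small affine open $U_1=Z_1\setminus\Delta_1$, mapping isomorphically into $Z$, with standard \'etale coordinates $(x^1,y^1)$ as in Section \ref{sec:lift}. Take for $(x^0,y^0)$ the ratios of linear forms on $Z$. Let $\Delta_0$ be the sum of the divisors of these forms, of their Jacobian, and of the Jacobian of $x^0$ in $\det(\Omega_Z/W)$. By Lemma \ref{lem:generic}, we may assume that $\min(\lambda_{\Delta_0},\lambda_{\Delta_1})$ is null.

Put $U=U_1\setminus\Delta_0$. Translate and scale $(x^1,y^1)$ so that they identify an open subset of $U^{\an}$ with the unit polydisc. From now on, $\partial$ denotes the leafwise derivations dual to $x^0$. Outside $\Delta_0$, the forms $\theta^0=dy^0-(\partial y^0)dx^0$ are a frame of $W$.

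\begin{lemma}\label{lem:defect}
For each $k$ there is a function $L\geq1$ with $\langle L\rangle\leq2\epsilon_0$ and $L\leq C(1+\lambda_{\Delta_1})$, such that $\log|\partial^\gamma y^0|\leq|\gamma|L+C\lambda_{\Delta_0}$ for $1\leq|\gamma|\leq k$.
\end{lemma}
\begin{proof}
Let $Z'$ be a higher model of $F'$. The determinant of $\Omega_Z/W\to\Omega_{Z'}/W$ defines an effective divisor $E(Z')$ of degree at most $\epsilon_0$, and this divisor increases with $Z'$. Outside $\Delta_0$, the derivations $\partial$ take regular functions on $Z'$ to functions with poles at most $E(Z')$.

Suppose that, outside $\Delta_0$, $\partial^\gamma y^0=h/e^{2|\gamma|}$ locally, with $h$ regular and $e$ an equation of $E(Z')$ on a higher model $Z''$. By Leibniz's rule, the next derivatives have poles at most $(2|\gamma|+2)E(Z'')$. By induction, there is $E$ of degree at most $\epsilon_0$ such that $\partial^\gamma y^0$ has poles at most $2|\gamma|E+C\Delta_0$ for $|\gamma|\leq k$. These functions are regular on $U$. So the least $L\geq1$ satisfying the last inequality of the lemma works, for $C$ large.
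\end{proof}

Near the singularities of the foliation, a tame jet stays bounded only under slides of size about $e^{-L}$. We therefore add variables that allow us to adjust $\tilde x^0$. Let $Y=Z_1\times\PP^1$, with coordinate $b$ on $\PP^1$. On $Y$ we use the divisors $\Delta_0+\{b=0\}$ and $\Delta_1+\{b=\infty\}$ and the bundle $V=W\oplus\OO(-1)^{s+1}$.

Write $v_j=(y_j,a_j,b_j)$, where $y_j$ is expressed in the frame of $W$ given by $(x^1,y^1)$, and $a_j$ has $s$ entries. Let $\mathcal S$ be the integral closure of $\OO(U)[b,v]$ in $\KK$. Let $\mathcal S_0\subset\mathcal S$ be the normal subring obtained by adjoining compatible $p$-power roots of the entries of $x^0,x^1,y^1,b,v$. A $\mathsf C$-point of $\mathcal S_0[1/b]$ determines
\[
q=\Bigl([x^1],\ [y^1]+\sum_{j\geq1}\eps^j[y_j]\Bigr),\qquad\tilde a=\sum_{j\geq1}\eps^j[a_j],\qquad\tilde b=[b]+\sum_{j\geq1}\eps^j[b_j].
\]
Let $\tilde y^0$ be the $y^0$-coordinate of the jet equivalent to $q$ with $\tilde x^0=[x^0]+\tilde a/\tilde b$.

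Here $\rho$, $\tilde c$ and $\tilde g$ come from Theorem \ref{thm:lift}, applied to the coordinates $(x^1,y^1)$ on $U$. We include in $\Psi$ both sets of coordinates, the non-zero $\partial^\gamma y^0$ with $|\gamma|\leq k$, and enough functions to express our Weil functions and $L$.

\begin{lemma}\label{lem:digits}
There are $a$, independent of $k$, and a constant $c(k)$ with the following property. For almost all indices and every $N$, there is a change of charts of order $a$ and constant $c(k)$, defined over $\mathcal S[1/b]$, such that
\[
\max_j|\theta^0(u_j)+(\partial y^0)a_j/b|\leq\max(1,\|\tilde y^0\|)
\]
at all points of $\mathcal S[1/b]$ where $\Psi$, $v$ and $b^{\pm1}$ are bounded by $N$.
\end{lemma}
\begin{proof}
We first approximate the carries of addition by algebraic functions. Consider the ring spanned by the homogeneous elements, of degree in $\ZZ[1/p]$, of an absolute integral closure of $\OO_K[X_1,X_2]$. Its completion is perfectoid. The element $[X_1]+[X_2]$ has degree one under scaling by Teichm\"uller units, and hence so do its successive digits. Thus, for every $N'$, there are integral functions $S_i$, homogeneous of degree one, with
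\begin{equation}\label{eq:carry}
[X_1]+[X_2]\equiv[X_1+X_2]+\sum_{i=1}^k\eps^i[S_i]\pmod{p^{N'}}.
\end{equation}
For both kinds of absolute value, $|S_i|\leq\max(|X_1|,|X_2|)$.

Call a finite sum of terms $\eps^i[h]$, with $h\in\mathcal S[1/b]$, an \emph{expression}. Assume the hypotheses of \eqref{eq:order}, and define the \emph{size} of an expression as $\max|h|\Lambda^{-i}$. Size is submultiplicative. By \eqref{eq:carry}, we can reduce an expression to one term for each $i$. The error is arbitrarily small on the bounded set under consideration. The new terms have size at most $\Lambda^{-1}$ times the original size.

In what follows, the exponents $C$ do not depend on $k$. For the second kind of absolute value, the bounds hold up to factors depending only on $k$, because $\tilde c$ is bounded.

Let $q_0$ be the jet $([x^1],[y^1])$. Let $\Upsilon(x^1,y^1,h)=0$ be the standard \'etale equation of $U_1$. After carrying, $\Upsilon([x^1],[y^1],[h])$ has no constant term and has size at most $\delta^C/\Lambda$. By Newton's method, $h(q_0)-[h]$ is a power series in this expression, whose $n$-th coefficient has size at most $\delta^{Cn}$. So, for $a$ large, a function $\varphi\in\OO(U)$ with poles of order at most $n$ satisfies $\varphi(q_0)=[\varphi]$ up to an expression of size at most $\delta^{Cn}/\Lambda$.

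Now $\tilde y^0$ is a Taylor series in $\sum\eps^j[y_j]$ and $[x^0]-x^0(q_0)+\tilde a/\tilde b$. Both arguments have size at most $\delta^{C-a}$. The coefficients of order $n$ are values at $q_0$ of functions with poles of order $O(n+1)$. After carrying, the $j$-th digit is therefore $\theta^0(v_j)+(\partial y^0)a_j/b$, plus terms that involve only $v_1,\dots,v_{j-1}$ and have size at most $\delta^{C-2a}$. Define $\theta^0(G_j)$ to be the sum of these terms, and let the other components of $G_j$ be zero. Then \eqref{eq:order} holds for $a$ large.
\end{proof}

Let $R$ be given by Proposition \ref{prop:aux}. Fix a large $k$ with
\begin{equation}\label{eq:k}
R(\deg\Delta_1+2\epsilon_0)-H_kc_0/2<-1 .
\end{equation}
For each index, apply Lemma \ref{lem:digits} with $N=e^{TS}$, and take $P$ and $m$ from Proposition \ref{prop:aux}. By \eqref{eq:P}, $P$ is integral over $\OO(U_1)[b,v]$.

\subsection{The auxiliary function is small}
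Fix $\nu\geq1$. Let $K'$ be the completed algebraic closure of $K(z_1,\dots,z_\nu)$ for the Gauss norm. Each $z_i\in\Sigma(K')$ has harmonic measure $\omega$. The tuple of points $p_i=f(z_i)$ is $K$-generic in $U^\nu$. Choose a point $\zeta_i$ of $\mathcal R$ above $z_i$. By Theorem \ref{thm:lift}, the jet $\tilde g(\zeta_i)$ has bounded norm.

For $\tau>0$, let $\mathcal T$ be the set of $K'$-points of $\mathcal S[1/b]$ such that $\|\tilde a\|,\|\tilde b\|\leq1$ and $q$ is equivalent to a jet within $e^{-\tau t}$ of some $\tilde g(\zeta_i)$.

\begin{proposition}\label{prop:small}
There is $\tau\geq1$, independent of $\nu$, such that $|P|\leq e^{-mt}$ on $\mathcal T$ for almost all indices.
\end{proposition}
\begin{proof}
Let $\pi\in\mathcal T$ be attached to $\zeta_i$. We construct a homomorphism $\mathcal S_0\to\mathcal R$ that specializes to $\pi$ at $\zeta_i$.

We use two facts. First, the functions $\log|\psi|$, with $\psi$ a root of a unit on $\Sigma$, are dense in the space of real functions on $\partial\Sigma$. Second, for $h\in\mathcal R$, the maximum of $\log|h|$ over the fibers of $\mathcal R$ is subharmonic on $\Sigma_{K'}$. This follows from the minimal polynomial of $h$.

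\emph{Moving the jet.} Put $\mathsf h=1+\sum_{\varphi\in\Psi}|\log|\varphi||$. Choose $\psi$ as above with $|\log|\psi|+C'\mathsf h|\leq1$ on $\partial\Sigma$, where $C'$ is large. Then $|\psi(\zeta_i)|\geq e^{-\tau t}$ for a constant $\tau$.

Add to the coordinates of $\tilde g$ a vector $[\psi]\sigma$, with $\sigma$ in the unit ball over $B(K')$. By Hensel's lemma and the maximum principle, this defines a jet over a point $g'\in U(\mathcal R)$. Above $\partial\Sigma$, the functions in $\Psi$ keep their absolute values, and the new jet is equivalent to a tame one. Indeed, sliding there multiplies errors by at most $e^{C\mathsf h}$.

Choose $\sigma$ so that at $\zeta_i$ we obtain a jet equivalent to $q(\pi)$. Choose roots of $x^0,x^1,y^1$ along $g'$ that agree with $\pi$ at $\zeta_i$, and slide to $\tilde x^1=[x^1]$. This defines $q$ over $\widehat{\mathcal R}$.

\emph{Interpolation.} Split $\partial\Sigma$ into the set $\partial_0$ where $\lambda_{\Delta_0}\leq\lambda_{\Delta_1}$ and its complement $\partial_1$. The fibers of $\mathcal R$ over $\partial\Sigma$ are profinite, and tameness up to a factor $2$ holds on a neighborhood of each tame jet. By compactness and weak approximation, there is $\tilde e=\sum_{j\geq1}\eps^j[e_j]$, with the entries of $e_j$ in $\mathrm{Frac}\,\mathcal R$, such that:
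\begin{itemize}
\item above $\partial_0$, the jet $q'$ equivalent to $q$ with $\tilde x^0=[x^0]+\tilde e$ satisfies $\|\varphi(q')\|\leq2|\varphi|$ for all $\varphi\in\Psi$;
\item above $\partial_1$, we have $\|\tilde e\|\leq1$.
\end{itemize}
Choose $\beta\in\mathcal R$ such that $\beta$ and all $\beta e_j$ are integral and vanish at $\zeta_i$, and such that $L\leq\log|\beta|\leq L+1$ on $\partial\Sigma$. A polynomial times a root of a unit will do. Put
\[
\tilde a=[\beta]\tilde e+\tilde a(\pi),\qquad\tilde b=[\beta]+\tilde b(\pi).
\]
These elements of $B(\widehat{\mathcal R})$ have the required values at $\zeta_i$. Above $\partial\Sigma$ we have
\begin{equation}\label{eq:interp}
\log|b|=L+O(1),\qquad\|\tilde a/\tilde b-\tilde e\|\leq e^{-L}\max(1,\|\tilde e\|).
\end{equation}
After arbitrarily small changes, made successively, the digits of $q,\tilde a,\tilde b$ lie in $\mathcal R$ and agree with $\pi$ at $\zeta_i$, as do suitable roots of them. This gives the desired homomorphism.

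\emph{The boundary estimate.} Above $\partial_1$, the functions $\lambda_{\Delta_1}$ and $L$ are null. Since $q$ is a slide of a tame jet, $\log^+|y_j|\leq C(1+\lambda_{\Delta_1})$. So $N_1$ is null there.

Above $\partial_0$, the function $\lambda_{\Delta_0}$ is null. Hence so are $\log^+|x^0|$, $\log^+|y^0|$, $\log^+|\partial y^0|$ and $\log^+\|\tilde e\|$. We have
\[
\tilde y^0=\sum_\gamma(\partial^\gamma y^0)(q')\,(\tilde a/\tilde b-\tilde e)^\gamma/\gamma! .
\]
By Lemma \ref{lem:defect} and \eqref{eq:interp}, $\log^+\|\tilde y^0\|$ is null. So are $\log^+|a_j/b|$ and $\log^+|b_j/b|$. By Lemma \ref{lem:digits}, $N_0$ is null at all points of $\mathcal S$ above the given point of $\mathcal S_0$.

All these bounds are uniform in $\pi$. Above $\partial\Sigma$, \eqref{eq:P} now bounds $\frac1m\log|P|$, and likewise its conjugates over $\mathcal S_0$, by
\[
R(\lambda_{\Delta_1}+L)-H_k\bigl(\lambda_{\det W}-(s+1)L\bigr)+\text{null}.
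\]
By \eqref{eq:k}, the integral of this function is at most $-t$. Apply subharmonicity to the coefficients of the minimal polynomial of $P$ over $\mathcal S_0$.
\end{proof}

\subsection{The zero estimate}
We show that Proposition \ref{prop:small} is impossible for large $\nu$. The degrees of the roots occurring in $P$ are unbounded, so we use Galois conjugation in place of differentiation.

Multiply the chosen roots of a digit $v$ by the $\gamma$-th power of a fixed compatible system of primitive roots of unity, where $\gamma\in\ZZ_p$. This multiplies $[v]$ by $1+\gamma\varpi\eps+\cdots$, where $|\varpi|=\rho|p|^{1/(p-1)}=e^{-o(t)}$. To represent the same element of $B$, the next digit $u$ must be replaced by $u-\gamma\varpi v$. The next lemma is a quantitative form of the fact, familiar from the work of Tate and Faltings, that this cocycle does not split.

\begin{lemma}\label{lem:tate}
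Let $E$ be the completion of $\mathsf C(v)$ for the Gauss norm. Let $\kappa\colon\mathrm{Gal}(\overline E/E)\to\ZZ_p$ be the Kummer character of $v$, and put $\sigma*x=\sigma x+\kappa(\sigma)\varpi v$. Then, for all $x,x'\in\overline E$,
\[
\int\log^+\frac1{|\sigma*x-x'|}\,d\sigma\leq1+\log\frac{p^2}{|\varpi|}.
\]
\end{lemma}
\begin{proof}
Let $n$ be the index of the $*$-stabilizer of the closed ball of radius $r$ around $x$. Let $y$ be the sum of $\sigma*x$ over coset representatives. Then $|\sigma y-y+n\kappa(\sigma)\varpi v|\leq r$ for all $\sigma$.

In particular, $\ker\kappa$ moves $y$ by at most $r$. By Ax's theorem \cite{Ax}, $y$ is within $p^2r$ of $E(v^{1/p^\infty})$. The projection of this field onto $E$ that kills non-integral powers of $v$ is Galois invariant and has norm one. Applying it with $\kappa(\sigma)=1$ gives $|n\varpi|\leq p^2r$. So the set of $\sigma$ with $|\sigma*x-x'|\leq r$ has measure at most $1/n\leq p^2r/|\varpi|$. Now integrate over $r$.
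\end{proof}

By a \emph{polynomial of degree at most $N$} we mean a finite sum of monomials in $x^1,y^1,b,v$, with exponents in $\ZZ[1/p]\cap[0,N]$ and coefficients in $H^0(Z_1,N\Delta_1)$. Let $\|Q\|$ be its Gauss norm. By the Bernstein--Walsh inequality, $|Q|\leq C^N\|Q\|$ on $\mathcal T$. We call $Q\neq0$ \emph{$\theta$-small} if, for some $N\geq1$, it has degree at most $N$ and $|Q|\leq e^{-\theta Nt}\|Q\|$ on $\mathcal T$.

In each step below, $\theta\in(0,1)$ may decrease, but it stays independent of $\nu$ and of the index.

\emph{Step 1: a small polynomial.} Consider the minimal polynomial of $P$ over the field generated over $K(Y)$ by the roots of $x^1,y^1,b,v$. Its $i$-th coefficient is a polynomial of degree $O(im)$, by \eqref{eq:P}. It is at most $e^{-imt}$ on $\mathcal T$. By the normalization of $P$, one of these coefficients has Gauss norm one, and so it is $\theta$-small.

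On $\mathcal T$, the variables $b,a_j,b_j$ and their roots range freely over the unit polydisc with $b\neq0$. Taking a coefficient of maximal norm eliminates them.

\emph{Step 2: eliminating a digit.} Order the entries of $y_1,\dots,y_k$ by increasing level. Let $u$ be the last one occurring in a $\theta$-small polynomial $Q$, and let $v$ be the preceding digit of the same coordinate. The bound for $Q$ holds for all choices of roots of $u$. By taking a coefficient of a characteristic polynomial, as in Step 1, we may assume that only integral powers of $u$ occur. We may also assume that $\|Q\|=1$ and that $Q$ involves $u$.

Let $Q'$ be obtained from $Q$ by the substitution attached to some $\gamma\in\ZZ_p$ above. Since $\mathcal T$ is defined by conditions on jets, $Q'$ satisfies the same bound. Put
\[
G(w)=\mathrm{Res}_u\bigl(Q(u),Q'(u-w)\bigr).
\]
Its zeros are the differences of the roots of $Q$ and $Q'$. At the Gauss point of the other variables, the roots of $Q'$ are the $\sigma*x$, where $x$ runs over the roots of $Q$ and $\kappa(\sigma)=\gamma$. By Lemma \ref{lem:tate}, we can choose $\gamma$ so that $\|G(0)\|\geq e^{-o(t)N^2}\|G\|$.

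Let $Q_0,Q'_0$ be coefficients of $Q,Q'$, as polynomials in $u$, of norm one. We claim that $Q_1=G(0)(Q_0Q'_0)^N$ is $\theta'$-small, with $\theta'$ depending only on $\theta$ and $\tau$. Its degree is $O(N^2)$, and it does not involve $u$.

Consider a point of $\mathcal T$. If $|Q_0|$ or $|Q'_0|$ is at most $e^{-\theta Nt/2}$ there, the required bound is clear. Suppose not. The projection of $\mathcal T$ contains the disc of radius $e^{-2\tau t}$ around the given value of $u$, with the earlier variables fixed. On this disc, $Q$ and $Q'$ are at most $e^{-\theta Nt}$. On the concentric disc of radius $e^{-\theta t/4}$, their suprema are at least $C^{-N}e^{-3\theta Nt/4}$. So each has at least $\theta N/(10\tau)$ roots in the larger disc. At our point we get
\[
|G(0)|\leq C^{N^2}\|G\|\exp\Bigl(-\frac{\theta t}4\Bigl(\frac{\theta N}{10\tau}\Bigr)^2\Bigr),
\]
which proves the claim.

\emph{Step 3: the base.} Repeat Step 2 until no $y_j$ remains. Then remove the roots of $x^1,y^1$ as in Step 1. We obtain $Q\in H^0(Z_1,N\Delta_1)$ with $\|Q\|=1$ and $|Q|\leq e^{-\theta Nt}$ on the balls of radius $e^{-2\tau t}$ around $p_1,\dots,p_\nu$.

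Put $n=\dim Z\geq2$. Let $p_0$ be the Gauss point of our polydisc, viewed as a point over an extension of $K'$. Then $p_0,\dots,p_\nu$ are independent generic points of $Z_1$. Their ideal has regularity $O(\nu^{1/n})$, as one sees by specializing them into a zero-dimensional complete intersection. By Bertini's theorem, they lie on a smooth connected curve of degree $O(\nu^{1-1/n})$. This curve does not depend on the index.

Fix disjoint discs on it around $p_1,\dots,p_\nu$. Since $|Q(p_0)|=1$, the Bernstein--Walsh inequality on the curve shows that the supremum of $|Q|$ on each disc is at least $C^{-N}$. For almost all indices, $Q$ therefore has at least $\theta N/(3\tau)$ zeros in each disc. B\'ezout's theorem gives $\nu\theta/(3\tau)=O(\nu^{1-1/n})$, which is false for large $\nu$. Thus Assumption \ref{ass} is untenable.

\begin{proof}[Proof of Theorem \ref{thm:main}]
A Zariski dense map from $\Gm$ lifts to a smooth projective birational model of $X$. We have just shown that this is impossible.
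\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
The Zariski closure of an analytic image of $\mathbb G_m$ is of general type, so it is a point by Theorem \ref{thm:main}. An abelian variety cannot dominate a positive-dimensional variety of general type. By \cite[Proposition 2.16]{JV}, these two facts imply that $X$ is $K$-analytically Brody hyperbolic.
\end{proof}

\end{document}
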